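# Crystal structure and superfluid fraction of the soft-core supersolid at strong coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Gross–Pitaevskii model of a supersolid with a step interaction, at large coupling $\Lambda$ and uniformly in the size of the sample. We first obtain the ground-state energy at orders $\Lambda$ and $\Lambda^{2/3}$. All close packings tie at the first order. We then prove that the second order breaks the tie: outside a vanishing fraction of the volume, the ground state is a hexagonal close packed crystal of polyhedral droplets. No lattice and no droplet shape is assumed. Finally, for periodic cells of bounded size, we determine the exact exponential rate at which the superfluid fraction vanishes.

## I. Introduction

In a supersolid, part of the mass of a crystal does not follow a slow motion of its container. Leggett [1] proposed this nonclassical inertia as the test of supersolidity. Pomeau and Rica [2] introduced a simple setting in which to study it, the Gross–Pitaevskii equation with a soft-core interaction. The model has a single parameter $\Lambda$, and its superfluid fraction is given by a homogenization formula [3]. During, Josserand, Pomeau and Rica [4] describe its three-dimensional ground state as hexagonal close packed (hcp), and support this by a simulation at $\Lambda=429$. They also argue that the superfluid fraction of a dense crystal is set by the density at a saddle point, and is exponentially small in $\sqrt\Lambda$.

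Later calculations do not agree with one another. Ancilotto, Rossi and Toigo [5] found the face-centered cubic (fcc) crystal slightly below hcp throughout the range they explored. At their larger couplings the superfluid fraction followed an approximate power law. Prestipino, Sergi and Bruno [6], using Gaussian trial functions, found the sequence fluid, fcc, hcp. Both works compare a few prescribed lattices.

The closest rigorous work is that of Aftalion, Blanc and Jerrard [7]. In a fixed container, they showed that the limit $\Lambda\to\infty$ leads to a sphere packing problem, and then to the minimization of a sum of Dirichlet eigenvalues over the supports of the peaks. They solved the second problem in one dimension (see also [8]), and expected nearly hexagonal supports in two. They also bounded the superfluid fraction from below by an exponential in $\sqrt\Lambda$. Lewin and Nam [9] proved that infinite ground states are not uniform at high density, without identifying their structure. In three dimensions sphere packing cannot identify it, because infinitely many stackings have the same density.

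This leaves three questions.

> *I – Which crystal is selected at large $\Lambda$, when every competitor is allowed?*
>
> *II – What are the size, the shape and the energy of its peaks?*
>
> *III – How small is its superfluid fraction?*

Section II states our answers. Section III solves a problem for a single droplet and explains why it favors hcp. Section IV extracts a sharp bound on excess volume from Hales' computer-assisted proofs of the Kepler conjecture [10,11]. Section V reduces the full energy to the droplet problem, and Section VI treats the superfluid fraction.

## II. The mean-field model at large $\Lambda$

### A. The energy

Let $\psi$ be periodic with respect to a lattice $\Gamma$, and let $\langle\cdot\rangle$ be the average over $T=\mathbb R^3/\Gamma$. In the units of [4], the energy density is

$$
\mathcal E[\psi]=\Big\langle \tfrac12|\nabla\psi|^2+\tfrac\Lambda2|\psi|^2\,(U*|\psi|^2)\Big\rangle,\qquad U=\tfrac{3}{4\pi}\mathbf 1_{|x|<1},\qquad \langle|\psi|^2\rangle=1 .
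$$

We write $\mathcal E_0(\Lambda)$ for its infimum over all $\psi$ and all $\Gamma$. Replacing $\psi$ by $|\psi|$ does not raise the energy, so we take $\psi\ge0$. Set

$$
\rho=\sqrt2\,\psi^2,\qquad W(x)=\int_{|y-x|<1}\rho(y)\,dy,\qquad \varepsilon=\Big(\frac{2\sqrt2\,\pi}{3\Lambda}\Big)^{1/3}.
$$

Then $\langle\rho\rangle=\sqrt2$ and

$$
\mathcal E=\frac{3\Lambda}{8\pi}\Big(\frac1{\sqrt2}+F\Big),\qquad F=\varepsilon^3\langle|\nabla\sqrt\rho|^2\rangle+\tfrac12\langle\rho W\rangle-\frac1{\sqrt2}. \tag{1}
$$

### B. Close packings

A *packing* is a set of points at mutual distances at least 1. A *Barlow packing* is any close stacking of triangular layers of spacing 1. It has $\sqrt2$ sites per unit volume. It tiles space by regular tetrahedra and octahedra, with two of each around every edge.

The *shell* $S_p$ of a site $p$ is the set of twelve unit vectors pointing to its neighbors. These vectors sum to zero. Up to rotation a shell is one of

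$$
S_{\rm fcc}=H\cup Q\cup(-Q),\qquad S_{\rm hcp}=H\cup Q\cup\sigma Q .
$$

Here $H$ is a horizontal regular hexagon, $Q$ is the triangle of neighbors at height $\sqrt{2/3}$, and $\sigma$ is the reflection in the horizontal plane.

For a convex body $K$, let $\lambda(K)$ be the first Dirichlet eigenvalue of $-\Delta$, and let $h_K(e)=\sup_{y\in K}e\cdot y$. For a shell $S$ define

$$
\lambda_S=\min\Big\{\lambda(K):\ \sum_{e\in S}h_K(e)=12\Big\}. \tag{2}
$$

We shall see that the minimizer $K_S$ is a polyhedron, unique up to translation. We center it at the origin, and call $u_S$ the normalized positive ground state of $(2\lambda_S/3)^{1/3}K_S$.

### C. Main results

**Theorem 1.** *One has $8.07<\lambda_{\rm hcp}<\lambda_{\rm fcc}<\pi^2$, and as $\Lambda\to\infty$,*

$$
\mathcal E_0(\Lambda)=\frac{3\Lambda}{8\sqrt2\,\pi}+\frac92\Big(\frac{3\lambda_{\rm hcp}}{32\pi^2}\Big)^{1/3}\Lambda^{2/3}+o(\Lambda^{2/3}).
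$$

The coefficient of $\Lambda^{2/3}$ therefore lies between $1.91$ and $2.05$.

Call a sequence of periodic states *nearly optimal* if $\Lambda_k\to\infty$ and $\mathcal E[\psi_k]=\mathcal E_0(\Lambda_k)+o(\Lambda_k^{2/3})$. Call a point $z$ *$\theta$-perfect* if there are an hcp packing $\mathcal H$, in any position and orientation, and points $c_p$ with $|c_p-p|<\theta$, such that

$$
\Big\|\sqrt\rho-\sum_{p\in\mathcal H}\varepsilon^{-3/2}\,u_{S_p}\Big(\frac{\cdot-c_p}{\varepsilon}\Big)\Big\|_{L^2(B(z,1/\theta))}<\theta .
$$

**Theorem 2.** *For every nearly optimal sequence and every $\theta>0$, the volume fraction of $\theta$-perfect points tends to one. Ground states in periodic cubes of side $\ell_k\gg\Lambda_k^{1/3}$ are nearly optimal.*

There is no upper limit on $\ell_k$, so the thermodynamic limit may be taken first.

The superfluid fraction, averaged over directions, is [3,4]

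$$
f^{ss}=\frac13\sum_{i=1}^3\ \min_{\chi\ \text{periodic}}\big\langle|\psi|^2\,|e_i+\nabla\chi|^2\big\rangle ,
$$

where $e_1,e_2,e_3$ is an orthonormal basis. For an hcp packing $\mathcal H$, let $N(x)$ be the number of sites at distance less than 1 from $x$. Define a distance, with no free parameter, by

$$
d(x,y)=\inf_{\text{paths from }x\text{ to }y}\int\sqrt{N-1}\,ds,\qquad d_*=\min_{p\ne q\in\mathcal H}d(p,q).
$$

**Theorem 3.** *Let the lattices $\Gamma_k$ converge to a lattice $\Gamma$. Let $\psi_k$ be a ground state with periods $\Gamma_k$, and suppose that the sequence is nearly optimal. Then*

$$
\log f^{ss}=-\big(d_*+o(1)\big)\Big(\frac{3\Lambda}{2\sqrt2\,\pi}\Big)^{1/2},\qquad \sqrt3\le d_*\le\sqrt5 .
$$

Such lattices $\Gamma_k$ are constructed in Section III C.

## III. The shape of a single droplet

### A. Kinetic energy against pressure

For $u\in H^1(\mathbb R^3)$ with $u\ge0$ and $\|u\|_2=1$, let $h_u(e)$ be the essential supremum of $e\cdot y$ on $\{u>0\}$. Put

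$$
J_S(u)=\int|\nabla u|^2+\frac14\sum_{e\in S}h_u(e).
$$

The second term will be the cost of pushing the twelve neighbors away. Since $\sum_S e=0$, the functional $J_S$ is translation invariant.

**Lemma 1.** *The minimum of $J_S$ is $j_S=\frac92(2\lambda_S/3)^{1/3}$. Every minimizing sequence converges in $L^2$, after translations, to $u_S$. The body $K_S$ is unique up to translation and has the symmetries of $S$.*

*Proof.* If $J_S(u)<\infty$, then $u$ vanishes outside the bounded polyhedron
$$K_u=\{y: e\cdot y<h_u(e)\ \text{for all } e\in S\}.$$
Hence $\int|\nabla u|^2\ge\lambda(K_u)$.

Place the center of mass of $u^2$ at the origin. Then every $h_u(e)$ is nonnegative, so a bound on $J_S(u)$ confines $u$ to a fixed ball. By Rellich's theorem and lower semicontinuity, every minimizing sequence has a subsequence converging in $L^2$ to a minimizer. A minimizer $u$ is the ground state of $K_u$.

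If $K$ is normalized as in (2), the ground state of $tK$ has $J_S=\lambda(K)/t^2+3t$. This is least at $t=(2\lambda(K)/3)^{1/3}$, where it equals $9t/2$. This gives $j_S$ and shows that (2) is attained.

For convex bodies, $\lambda^{-1/2}$ is concave under Minkowski addition, with equality only for homothetic bodies [12]. The constraint in (2) is linear under this addition. Two minimizers of (2) are therefore translates of each other. Uniqueness implies the symmetry. ∎

### B. Hexagonal or cubic?

Let $P_S=\{y:e\cdot y<1\text{ for all }e\in S\}$. Then $P_{\rm fcc}$ is the rhombic dodecahedron and $P_{\rm hcp}$ is the trapezo-rhombic dodecahedron. Both have volume $4\sqrt2$ and twelve faces of equal area.

The symmetries of $S_{\rm fcc}$ act transitively on it, so $K_{\rm fcc}=P_{\rm fcc}$. For $S_{\rm hcp}$ there are two orbits. Thus $K_{\rm hcp}$ is obtained from $P_{\rm hcp}$ by placing the six vertical faces at a distance $1+s$ and the others at $1-s$, with $s$ chosen to minimize $\lambda$.

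**Lemma 2.** $\ 8.07<\lambda_{\rm hcp}\le\lambda(P_{\rm hcp})<\lambda(P_{\rm fcc})=\lambda_{\rm fcc}<\pi^2$.

*Proof.* The constraints coming from $H$ define a prism of horizontal radius $2/\sqrt3$. In the upper half of this prism, every downward vector $e$ of either shell satisfies $e\cdot y\le2/3$. So the two dodecahedra have the same upper half.

Let $v$ be the ground state of $P_{\rm fcc}$. It is even under $y\to-y$, so the upper half carries half of its norm and half of its energy. The function
$$\tilde v(y)=v(y_1,y_2,|y_3|)$$
belongs to $H_0^1(P_{\rm hcp})$ and has the same Rayleigh quotient. Hence $\lambda(P_{\rm hcp})\le\lambda(P_{\rm fcc})$.

If equality held, $\tilde v$ would be an eigenfunction, hence analytic. It would then equal $v$ on the convex set $P_{\rm hcp}\cap P_{\rm fcc}$. But a point of $\sigma Q$ lies on a face of $P_{\rm hcp}$, where $\tilde v=0$, and inside $P_{\rm fcc}$, where $v>0$. So the inequality is strict.

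The bound $\pi^2$ holds because $P_{\rm fcc}$ strictly contains the unit ball. Since the faces of $P_S$ have equal areas, Minkowski's mixed volume inequality gives $|K|\le4\sqrt2$ for every $K$ admissible in (2). The Faber–Krahn inequality then gives $\lambda(K)\ge\pi^2(\pi/\sqrt{18})^{2/3}>8.07$. ∎

From now on $j=j_{\rm hcp}$. By (1), the expansion in Theorem 1 is equivalent to $\inf F=\sqrt2\,j\varepsilon+o(\varepsilon)$.

### C. A trial crystal

Let $h_\parallel$ and $h_\perp$ be the values of $h_{u_S}(e)$, for $S=S_{\rm hcp}$, on the horizontal vectors and on the other vectors of $S$. Set
$$M={\rm diag}(2h_\parallel,\,2h_\parallel,\,3h_\perp-h_\parallel).$$
Then
$$e\cdot Me=2h_{u_S}(e)\quad(e\in S),\qquad {\rm tr}\,M=\tfrac12\sum_{e\in S} h_{u_S}(e).$$

For each $p\in\mathcal H$, place at $(I+\varepsilon M)p$ the droplet $u_{S_p}^2$, scaled to size $\varepsilon$ and to mass $m=\det(I+\varepsilon M)$. The mean density is $\sqrt2$.

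Take points $x,y$ in the droplets of $p$ and $p+e$. Then
$$e\cdot(y-x)\ge1+\varepsilon\, e\cdot Me-2\varepsilon h_{u_S}(e)=1.$$
So distinct droplets do not interact for small $\varepsilon$, and $W=m$ on each of them. Therefore

$$
F=\sqrt2\,\varepsilon\int|\nabla u_S|^2+\frac{m-1}{\sqrt2}=\sqrt2\,j\varepsilon+O(\varepsilon^2). \tag{3}
$$

This state is periodic under $(I+\varepsilon M)\Gamma$ for any period lattice $\Gamma$ of $\mathcal H$. To fit it into a periodic cube of side $\ell$, discard the droplets within distance 1 of the faces and multiply the density by $1+O(1/\ell)$. This changes $F$ by $O(1/\ell)$, which is $o(\varepsilon)$ when $\ell\gg\Lambda^{1/3}$.

## IV. The excess volume of a sphere packing

For a packing $X$ in a torus $T$, define the excess volume
$$V(X)=|T|-\#X/\sqrt2 .$$

Two packings are *$\eta$-close* in a region if each point of either one in that region is within $\eta$ of a point of the other. In the resulting local topology the packings of $\mathbb R^3$ form a compact space, and the Barlow packings form a closed subset.

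A point $x\in X$ is *good* if $X$ is $\eta$-close to a Barlow packing in $B(x,10)$. A *bond* is a pair of good points at distance less than $1.2$.

**Proposition 1.** *Let $X$ be a packing in a torus with sufficiently long periods.*

*(a) For every $\delta>0$, if $\eta$ is small enough (depending only on $\delta$), then*
$$
V(X)\ge\frac{1-\delta}{2\sqrt2}\sum_{\text{bonds }\{x,y\}}\big(|x-y|-1\big).
$$

*(b) For all $\eta,R>0$, the set of $z\in T$ such that $X$ is not $\eta$-close to a Barlow packing in $B(z,R)$ has volume at most $C_{\eta,R}V(X)$.*

The constant in (a) is sharp, as a uniform dilation shows.

### A. What is taken from the proof of the Kepler conjecture

A packing is *saturated* if no point can be added to it. We state Hales' results for saturated periodic packings, with his lengths divided by two. Sums are over one period.

*i) Stars* ([10], Section 1, in particular Theorems 1.6 and 1.7). Each $x\in X$ has a "decomposition star" $D_x$. It belongs to a fixed compact space and records the positions of the points near $x$. On this space there is a continuous function $\tau\ge0$, proportional to the maximal score minus the score, with
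$$\sum_x\tau(D_x)\le V(X).$$
If $\tau(D)=0$, the points within $1.255$ of the center form an fcc or an hcp shell. Moreover, a nonempty packing in which every point has such a shell is a Barlow packing ([11], Section 1.3).

*ii) Marchal cells* ([11], Sections 6.2 and 6.3, after [13]). Space is partitioned, up to null sets, into cells. Each cell comes from a list $x_0,\dots,x_3\in X$ whose Voronoi cells meet at a vertex. Put $\omega_0=x_0$, and let $\omega_i$ be the point nearest to $\omega_{i-1}$ in the intersection of the Voronoi cells of $x_0,\dots,x_i$.

The cell lies in the convex hull of the $x_i$ and the $\omega_i$. Its vertices are $x_0,\dots,x_{k-1}$ for some $0\le k\le4$, and its edges are the pairs of vertices. The solid angles of the cells at a point of $X$ sum to $4\pi$. Their dihedral angles along an edge shorter than $\sqrt2$ sum to $2\pi$.

*iii) Inequalities* ([11], Section 6.4, statements 6.92, 6.93 and 6.95). Let $s_0=3\arccos\frac13-\pi$ and
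$$
m_1=\frac{2\sqrt2\,s_0}{4\pi-20s_0},\qquad m_2=\frac{\sqrt2\,(6s_0-\pi)}{6(4\pi-20s_0)}\approx0.0254,\qquad L(s)=\max\Big(0,\frac{1.26-s}{0.26}\Big).
$$
For a cell $C$ put
$$
\gamma(C)=|C|-\frac{m_1}{4\pi}\sum_{\text{vertices}}{\rm sol}+\frac{m_2}{\pi}\sum_{\text{edges}}{\rm dih}\cdot L(\text{length}).
$$
An edge is *critical* if its length lies in a certain fixed subinterval of $(1.23,1.33)$. Three inequalities hold:

- $\gamma(C)\ge0$ if $C$ has no critical edge.
- The sum of $\gamma$ over all the other cells is nonnegative.
- $\sum_{y\ne x}L(|x-y|)\le12$ for every $x\in X$.

Since $m_1-12m_2=1/\sqrt2$, summing $\gamma$ over all cells gives

$$
V(X)=\sum_C\gamma(C)+m_2\sum_x\Big[12-\sum_{y\ne x}L(|x-y|)\Big]. \tag{4}
$$

### B. Proof of Proposition 1

Complete $X$ to a saturated packing $X'$. Then $V(X')\ge0$ and
$$V(X)=V(X')+\#(X'\setminus X)/\sqrt2 .$$

*Part (b).* Call a point of $X'$ *irregular* if its neighbors within $1.2$ are not $1/n$-close to a shell. By *i)* and compactness, there are at most $C_nV(X')$ irregular points.

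Again by *i)* and compactness, for $n$ large enough the following holds. If $B(z,n)$ contains no irregular point and no added point, then $X$ is $\eta$-close to a Barlow packing in $B(z,R)$. This proves (b).

*Part (a).* No point is added within distance 9 of a good point. We use only this neighborhood, so we may assume that $X$ is saturated. Near a good point $x$, space is tiled by nearly regular tetrahedra and octahedra. They are determined by the graph of distances less than $1.2$.

We claim that *every cell meeting $B(x,2)$ lies in one of these polyhedra*. By saturation, the list generating the cell and its points $\omega_i$ lie in $B(x,6)$. In a Barlow packing, the only points with four or more nearest sites are the centers of the polyhedra. So for small $\eta$, the Voronoi vertex $\omega_3$ is near the center of a polyhedron $P$, and $x_0,\dots,x_3$ are vertices of $P$. For $i=1,2$ there are two cases.

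- The points $x_0,\dots,x_i$ span an edge or a face of $P$. Its circumcenter has no nearer point of $X$, so it equals $\omega_i$, and it lies in $P$.
- They include two opposite vertices of an octahedron. The Voronoi cells of these two vertices can meet only near the center of $P$, so again $\omega_i\in P$.

The claim now follows from *ii)*.

Let $P$ have a good vertex. The cells in $P$ tile it, and they have no critical edge. Their angles add up to those of $P$, because the angles around each vertex and each edge have their full sums. The diagonals of an octahedron have $L=0$. Hence these cells contribute exactly $\gamma(P)$ to (4), where $\gamma(P)$ is defined by the same formula.

Substitution shows that $\gamma$ vanishes on the regular tetrahedron and octahedron of edge 1. Both polyhedra are infinitesimally rigid, and their edge lengths are smooth local coordinates on shapes. Extend $L$ linearly across $s=1$. By symmetry all edges then have the same partial derivative, and a dilation gives its value:

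$$
a_{\rm tet}=\frac{\sqrt2}{24}-\frac{m_2}{0.26}\frac{\alpha}{\pi},\qquad a_{\rm oct}=\frac{\sqrt2}{12}-\frac{m_2}{0.26}\frac{\pi-\alpha}{\pi},\qquad \alpha=\arccos\tfrac13 .
$$

Both numbers are positive. All edges have length at least 1, so for small $\eta$
$$\gamma(P)\ge(1-\delta)\,a_P\sum_{\text{edges}}(\text{length}-1).$$

At a good point $x$, the bracket in (4) equals $\sum_y(|x-y|-1)/0.26$, the sum running over its twelve neighbors. By *iii)* we may drop the remaining terms of (4). Each bond belongs to two tetrahedra and two octahedra, and has two good ends. Its coefficient is therefore at least $1-\delta$ times

$$
2a_{\rm tet}+2a_{\rm oct}+\frac{2m_2}{0.26}=\frac1{2\sqrt2}. \qquad ∎
$$

## V. The ground state in the large $\Lambda$ limit

Consider any sequence of periodic states with $\varepsilon_k\to0$ and $F_k=O(\varepsilon_k)$. Passing to a sublattice changes neither energy densities nor volume fractions. We may therefore assume that the shortest period tends to infinity. We often omit the index $k$, and write $B_R=B(0,R)$.

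### A. From a wave function to a random packing

Take a Poisson process on $T\times(0,\infty)$ with intensity $\rho(x)\,dx\,dt$. Keep a point if no earlier point lies at distance less than 1 from it. The kept positions form a random packing $X$. This is Matérn's second hard-core process [14]. Our use of it is a continuum version of the probabilistic proof of the Caro–Wei bound in graph theory [15].

A point $(x,t)$ is kept with probability $e^{-tW(x)}$, so $X$ has intensity $\rho/W$. Since
$$\rho W=\rho\,(W-1)^2/W+2\rho-\rho/W,$$
we obtain the exact identity

$$
F=\varepsilon^3\langle|\nabla\sqrt\rho|^2\rangle+\frac12\Big\langle\rho\,\frac{(W-1)^2}{W}\Big\rangle+\frac{\mathbb E\,V(X)}{\sqrt2\,|T|}. \tag{5}
$$

All three terms are nonnegative, so each is $O(\varepsilon)$. By Proposition 1(b), for every $n$ the function

$$
z\mapsto\int_{B(z,n)}\rho\frac{(W-1)^2}{W}+\mathbb P\big(X\text{ is not }\tfrac1n\text{-close to a Barlow packing in }B(z,n)\big)
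$$

has average at most $C_n\varepsilon$. Let $n=n_k\to\infty$ slowly enough. Markov's inequality gives sets $G_k$, of volume fraction tending to one, on which this function tends to zero uniformly.

In the next two subsections we fix any points $z_k\in G_k$ and move them to the origin.

### B. The crystal seen from a typical point

**Lemma 3.** *Along a subsequence there is a nonrandom Barlow packing $\mathcal B$ such that $\rho_k\to\sum_{p\in\mathcal B}\delta_p$ as measures, and $X_k\to\mathcal B$ in probability.*

*Proof.* If a ball of radius $1/2$ has mass $m\ge1$, then $W\ge m$ on it. It therefore contributes at least $(m-1)^2$ to $\int\rho(W-1)^2/W$. So the masses are locally bounded, and we may assume that $\rho_k$ converges to a measure $\nu$.

By the Cauchy–Schwarz inequality, $\rho-\rho/W\to0$ in $L^1_{\rm loc}$. We may also assume that $X_k$ converges in law. The limit $X_\infty$ is almost surely a Barlow packing, and its intensity is $\nu$.

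*Two Barlow packings that agree outside a bounded set are equal.* Indeed, let $\xi$ and $\xi'$ be nonzero periods of the first and of the second, and let $p$ belong to the first. Replacing $\xi,\xi'$ by multiples, we may put $p+\xi$, $p+\xi+\xi'$ and $p+\xi'$ outside the bounded set. These three points, taken in turn, belong to both packings. So $p$ belongs to the second, and the argument is symmetric.

Now fix $q\in{\rm supp}\,\nu$ and $r>0$. Let $E$ be the event that the earliest Poisson point in $B(q,1+r)$ lies in $B(q,r)$. On $E$ that point is kept. The probability of $E$ is $\rho_k(B(q,r))/\rho_k(B(q,1+r))$, which stays bounded away from zero.

Resample the Poisson process inside $B(q,1+r)$, conditioned on $E$, and call the resulting packing $\tilde X_k$. It has the law of $X_k$ given $E$, so its limits are also Barlow packings. It meets $B(q,r)$, and it agrees with $X_k$ outside $B(q,2+r)$. In any joint limit the two packings are therefore equal. Hence $X_\infty$ almost surely meets the closed ball of radius $r$ about $q$.

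Let $r\to0$, and let $q$ range over a countable dense subset of ${\rm supp}\,\nu$. We get ${\rm supp}\,\nu\subset X_\infty$ almost surely. The reverse inclusion holds because $\nu$ is the intensity. So $X_\infty$ is nonrandom and $\nu$ is its counting measure. ∎

### C. The energy of the droplets

Fix $\delta>0$, the corresponding $\eta$ from Proposition 1(a), and a large $R$. Define the local energy

$$
A_k(z)=\varepsilon^2\int_{B(z,R)}|\nabla\sqrt\rho|^2+\frac1{4\varepsilon}\,\mathbb E\sum_{\text{bonds in }B(z,R)}\big(|x-y|-1\big).
$$

By (5) and Proposition 1(a),

$$
\langle A_k\rangle\le\frac{|B_R|\,F_k}{(1-\delta)\,\varepsilon_k}. \tag{6}
$$

**Lemma 4.** *In the setting of Lemma 3, suppose that $A_k(0)$ is bounded. Along a subsequence, each $p\in\mathcal B\cap B_{R-3}$ has centers $c_{p,k}\to p$ with the following property. The restriction of $\sqrt{\rho_k}$ to $B(p,1/4)$, rescaled as $\varepsilon^{3/2}\sqrt{\rho_k}(c_{p,k}+\varepsilon y)$, converges in $L^2$ to a normalized function $u_p$. Moreover*

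$$
\liminf_k A_k(0)\ge\sum_{p\in\mathcal B\cap B_{R-3}}J_{S_p}(u_p).
$$

*Proof.* Let $Y_p$ be the position of the earliest Poisson point in $B(p,1/4)$. These variables are independent. The density of $Y_p$ is the normalized restriction of $\rho_k$ to that ball, whose mass tends to one.

A kept point in $B(p,1/4)$ must be $Y_p$. By Lemma 3, with probability tending to one, the $Y_p$ with $p\in B_{R-1}$ are all good points of $X_k$. For neighbors $p,q$ put
$$\beta_{pq}=(|Y_p-Y_q|-1)/\varepsilon .$$
On that event these variables are nonnegative, and their sum over neighboring pairs in $B_{R-1}$ has expectation at most $4A_k(0)$. In particular they are tight.

*The droplets have size $\varepsilon$.* Let $p\in B_{R-2}$, and let $Y_p'$ be an independent copy of $Y_p$. For each neighbor $q$, the variable $(|Y_p-Y_q|-|Y_p'-Y_q|)/\varepsilon$ is tight. Choose three neighbors in linearly independent directions. The distances to three points near them are uniformly bi-Lipschitz coordinates near $p$. Hence $(Y_p-Y_p')/\varepsilon$ is tight.

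Let $c_p$ be the vector of medians of the coordinates of $Y_p$. Then $c_p\to p$, and $(Y_p-c_p)/\varepsilon$ is tight. The first term of $A_k(0)$ bounds the rescaled functions in $H^1$ on balls that exhaust $\mathbb R^3$. By Rellich's theorem and tightness, a subsequence converges in $L^2$ to a normalized $u_p\in H^1$. The lower limit of the first term of $A_k(0)$ is at least $\sum_p\int|\nabla u_p|^2$.

*The bonds measure their widths.* The variables $(Y_p-c_p)/\varepsilon$ converge in law to independent variables $Z_p$ with densities $u_p^2$. Let $p\in B_{R-3}$ and $q=p+e$ with $e\in S_p$. Tightness shows that $(|c_q-c_p|-1)/\varepsilon$ is bounded, and we may assume that it converges to some $t$. Expanding the distance, $\beta_{pq}$ converges in law to
$$t+e\cdot Z_q-e\cdot Z_p .$$

This limit is almost surely nonnegative. By independence, $t\ge h_{u_p}(e)+h_{u_q}(-e)$. In particular $u_p$ has bounded support. The limit is thus at least

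$$
\big[h_{u_p}(e)-e\cdot Z_p\big]+\big[h_{u_q}(-e)+e\cdot Z_q\big],
$$

and both brackets are nonnegative. Apply Fatou's lemma, and assign each bracket to its own site. A site $p\in B_{R-3}$ receives
$$\frac14\sum_{e\in S_p}\big(h_{u_p}(e)-e\cdot\mathbb EZ_p\big)=\frac14\sum_{e\in S_p}h_{u_p}(e).\qquad ∎$$

### D. Proof of Theorems 1 and 2

Fix $\theta>0$ and put $R_\theta=1/\theta+5$. In the setting of Lemma 4, call a site *defective* if $J_{S_p}(u_p)\ge j+\zeta$. By Lemmas 1 and 2, for small $\zeta$ every other site has an hcp shell, and its profile $u_p$ is as close as we wish in $L^2$ to a translate of $u_{S_p}$.

Suppose that $B(w,R_\theta)\subset B_{R-3}$ contains no defective site. The type of the shell is constant on each layer, so $\mathcal B$ coincides with an hcp packing in $B(w,R_\theta-2)$. The mass of $\rho_k$ away from the sites tends to zero. Hence, for a suitable $\zeta=\zeta(\theta)>0$, the point $w$ is $\theta$-perfect for all large $k$.

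Let $I_k(z)$ be the volume of the points of $B(z,R)$ that are not $\theta$-perfect. We have shown that

$$
\limsup_k I_k(0)\le|B_{R_\theta}|\cdot\#\{\text{defective sites}\}+C_\theta R^2 .
$$

Every site has $J_{S_p}(u_p)\ge j$, and $B_{R-3}$ contains at least $\sqrt2|B_R|-CR^2$ sites. With $c_\theta=\zeta/|B_{R_\theta}|$, Lemma 4 gives

$$
\liminf_k\ \inf_{z\in G_k}\big[A_k(z)-c_\theta I_k(z)\big]\ge\sqrt2\,j\,|B_R|-C_\theta R^2 .
$$

Indeed, a violation would provide points $z_k\in G_k$, with $A_k(z_k)$ bounded, to which Lemmas 3 and 4 apply.

Outside $G_k$ the bracket is at least $-c_\theta|B_R|$. We now average over $z$, a device familiar from [16], and use (6). Then we let $R\to\infty$ and $\delta\to0$. If $\phi_k$ is the volume fraction of points that are not $\theta$-perfect, the result is

$$
\liminf_k\Big[\frac{F_k}{\varepsilon_k}-c_\theta\,\phi_k\Big]\ge\sqrt2\,j . \tag{7}
$$

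With (3) and Lemma 2, this proves Theorem 1. For a nearly optimal sequence, (7) forces $\phi_k\to0$. The assertion about cubes follows from Section III C. This proves Theorem 2. ∎

## VI. The superfluid fraction

We work under the hypotheses of Theorem 3 and set $\kappa=\varepsilon^{3/2}$. The cells are bounded. By Theorem 2, every subsequence therefore has a further subsequence along which $\rho_k\to\sum_{p\in\mathcal H}\delta_p$ on all of $\mathbb R^3$, where $\mathcal H$ is a $\Gamma$-periodic hcp packing. Since $d_*$ does not depend on the position of $\mathcal H$, it suffices to treat such a subsequence.

### A. The barrier between droplets

A point of a tetrahedron of $\mathcal H$, other than a vertex, is at distance less than 1 from all four vertices.

In an octahedron with vertices $\pm e_i/\sqrt2$, we may suppose that $x_1\ge x_2\ge x_3\ge0$. Unless $x$ is a vertex, it is at distance less than 1 from the three vertices $e_i/\sqrt2$. Its squared distance to $-e_3/\sqrt2$ is strictly convex, and is at most 1 at the four corners of this region. It is therefore less than 1 elsewhere in the region.

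So $N\ge3$ outside $\mathcal H$, and $N\ge4$ outside a discrete set. This gives $d(p,q)\ge\sqrt3\,|p-q|$. On the open segment between neighboring sites $N=6$, so $d(p,q)\le\sqrt5$ for neighbors. All other pairs have $d(p,q)\ge\sqrt6$. Thus $d_*$ is attained by neighbors, and $\sqrt3\le d_*\le\sqrt5$.

### B. The density in the barrier

The next lemma is an estimate of Agmon type, proved by the logarithmic transformation [17]. Some care is needed because $N$ is discontinuous.

**Lemma 5.** *The functions $v_k=-\kappa\log\sqrt{\rho_k}$ converge locally uniformly to $d(\cdot,\mathcal H)$.*

*Proof.* The function $\varphi=\sqrt{\rho_k}$ is positive and $C^2$, and it solves
$$-\kappa^2\Delta\varphi+W\varphi=\mu\varphi .$$
Multiplying by $\varphi$ and using (1) and (5) shows that $\mu\to1$. The potentials $W_k$ are uniformly bounded and converge to $N$ almost everywhere. Moreover $\liminf W_k(x_k)\ge N(x)$ whenever $x_k\to x$.

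Harnack's inequality and interior estimates on balls of radius $\kappa$ give $|\nabla\varphi|\le C\varphi/\kappa$ and $\varphi\le C\kappa^{-3/2}$. So a subsequence of $v_k$ converges locally uniformly to a Lipschitz, $\Gamma$-periodic function $v\ge0$. It vanishes on $\mathcal H$, where the mass concentrates. The equation becomes

$$
|\nabla v_k|^2-\kappa\Delta v_k=W_k-\mu . \tag{8}
$$

*Upper bound.* Integrate (8) against nonnegative test functions. Lower semicontinuity gives $|\nabla v|^2\le N-1$ almost everywhere. Let $N^+(x)$ count the sites at distance at most 1; this function is upper semicontinuous. Mollifying $v$ shows that its change along any path is at most $\int\sqrt{N^+-1}\,ds$. We must replace $N^+$ by $N$.

Let $\Sigma$ be the set of points $x$ that lie in the convex hull of the sites at distance exactly 1 from $x$. By Carathéodory's theorem, each such point is the circumcenter of at most four of these sites. So $\Sigma$ is discrete.

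If $x\notin\Sigma$, there is a vector $b$ with $b\cdot(x-p)>0$ for all sites $p$ at distance 1. Then $N^+(y+tb)\le N(y)$ for $y$ near $x$ and small $t>0$. Shift a path near $x$ by $tb$, and let $t\to0$. The change of $v$ along it is at most $\int\sqrt{N-1}\,ds$.

A simple path of finite length meets $\Sigma$ finitely many times, and $v$ is continuous. So the bound holds along every such path, and $v\le d(\cdot,\mathcal H)$.

*Lower bound.* The function $a=\sqrt{\max(N,3)-1}$ is lower semicontinuous. It defines the same distance $d$, since it differs from $\sqrt{N-1}$ only on $\mathcal H$. It is the increasing limit of continuous periodic functions $a_n\ge\sqrt2$. The associated distances $d_n$ increase to $d$, by compactness of paths of bounded length.

Let $w$ be a fine mollification of $(1-1/n)\,d_n(\cdot,\mathcal H)$. Then $|\nabla w|<a$ everywhere. The periodic function $v-w$ has a global minimum at some point $x_0$. The functions $v_k-w+|x-x_0|^2$ have local minima at points $x_k\to x_0$. Evaluating (8) there gives
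$$W_k(x_k)-\mu\le|\nabla w(x_0)|^2+o(1).$$
Hence $N(x_0)-1<a(x_0)^2$, which forces $x_0\in\mathcal H$. It follows that $v\ge w-\max_{\mathcal H}w$. Removing the mollification and letting $n\to\infty$ gives $v\ge d(\cdot,\mathcal H)$.

The limit is the same for every subsequence, so the whole sequence converges. ∎

### C. Proof of Theorem 3

*Upper bound.* Let $t<d_*/2$. The compact sets $\Omega_p=\{x:d(x,p)\le t\}$ are disjoint. Choose one site $p$ in each class modulo $\Gamma$. Multiply the function $-e_i\cdot(x-p)$ by a fixed cutoff equal to one near $\Omega_p$, the cutoffs of different sites having disjoint supports. Extend the sum of these functions $\Gamma_k$-periodically.

For large $k$ this gives a trial phase $\chi$ such that $e_i+\nabla\chi$ is uniformly bounded and vanishes on each $\Omega_p$ meeting a fixed cell. In the rest of the cell, Lemma 5 gives $\rho_k\le e^{-(2t-o(1))/\kappa}$. Hence
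$$\limsup\kappa\log f^{ss}\le-2t .$$

*Lower bound.* Let $t>d_*/2$. Some neighbors $p,q$ are joined by a path on which $d(\cdot,\mathcal H)<t$. If they lie in the same layer, $q-p$ is a period of $\mathcal H$. Otherwise, append the mirror image of the path in the layer of $q$; the new endpoint differs from $p$ by a period of $\mathcal H$. Repeating the path, we join $p$ to $p+\xi$, with $\xi\in\Gamma\setminus\{0\}$, inside the open set $\{d(\cdot,\mathcal H)<t\}$.

For large $k$ there is thus a path of bounded length from $p$ to $p+\xi_k$, where $\xi_k\in\Gamma_k$ and $\xi_k\to\xi$. On a tube of fixed radius around it, $\rho_k\ge e^{-2t/\kappa}$.

For any periodic $\chi$, the function $e_i\cdot x+\chi$ changes by $e_i\cdot\xi_k$ along each translate of the path. Average over small translates and use the Cauchy–Schwarz inequality. The integral of $|e_i+\nabla\chi|^2$ over the tube is then at least $c\,(e_i\cdot\xi_k)^2$. The tube meets a bounded number of cells, so summing over $i$ gives $f^{ss}\ge c'e^{-2t/\kappa}$.

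Letting $t\to d_*/2$ in both bounds yields $\kappa\log f^{ss}\to-d_*$. ∎

## VII. Conclusions and perspectives

At strong coupling the soft-core supersolid is hexagonal close packed, as proposed in [4]. Its droplets have size of order $\Lambda^{-1/3}$, and each is the Dirichlet ground state of a polyhedron with twelve faces. By (7), any other structure occupying a positive fraction of the volume costs an energy density of order at least $\Lambda^{2/3}$. The selection depends on the shape of the droplets, since spherical ones give the same energy for fcc and hcp at this order. If fcc is the ground state near freezing, as computed in [5], the model must change structure as $\Lambda$ grows, as predicted in [6].

Theorem 3 establishes, within the mean-field model, the saddle-point picture of [4] and identifies its exponent. It also shows that a power law for $f^{ss}$ cannot persist as $\Lambda\to\infty$.

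The results are asymptotic and give no value of $\Lambda$ beyond which hcp wins. Theorem 2 allows a vanishing density of defects or grain boundaries, so exact periodicity at finite $\Lambda$ remains open. For the same reason, Theorem 3 is proved only for cells of bounded size. The constants $\lambda_{\rm hcp}$ and $d_*$ are defined by explicit geometric problems, but we have only bounded their numerical values.
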